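\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\baselinestretch}{1.15}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\P{{\bf P}}
\def\G{{\cal G}}
\def\om{\omega}
\def\La{\Lambda}
\def\osc{\mathop{\rm osc}}

\begin{document}
\begin{center}
{\Large \bf Random Environments and Percolation:\\[.5ex]
Positive Association and a Harnack Inequality}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{3ex}
\begin{center}
{\bf Abstract}
\end{center}
We prove an FKG inequality for non-reversible random walks in random
environment. On any directed graph, if the transition vectors at different
sites are independent and elliptic, then every harmonic function with
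prescribed boundary values is positively associated. The reason is that
under uniform ellipticity such a function has the law of an increasing
function of independent uniform variables, although it is not monotone in the
environment. This makes the gluing methods of percolation available. We use
them to prove a Harnack inequality, in distribution and in mean, for
{\em every} elliptic i.i.d.\ environment on $\Z^2$ whose law is invariant under
a quarter turn. The disorder may be arbitrarily strong, and the constants do
not depend on the law. Consequences include a H\"older estimate for all
harmonic functions, a Beurling estimate, and sharp bounds for annealed harmonic
measure on a line.

\section{Introduction}
A random walk in random environment is a Markov chain whose transition
probabilities are sampled once and then held fixed. When they come from
i.i.d.\ resistances on the edges of a graph, Rayleigh's monotonicity principle
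turns questions about the walk into questions about percolation. Pemantle and
Peres (1996) showed that all such walks on a given graph are transient exactly
when percolation has a transient cluster for some $p<1$. Benjamini, Pemantle
and Peres (1998) produced transient clusters from random paths that rarely
intersect, and so reproved and extended the theorem of Grimmett, Kesten and
Zhang (1993) in $\Z^d$, $d\ge3$.

Far less is known when the transition vectors themselves are i.i.d. The walk is
then usually not reversible, and there is no Rayleigh principle: whether a
change at one site helps the walk to reach a target depends on the environment
at all the other sites. Directionally transient walks can be studied through
their regeneration times. For these, the directional zero-one law (Zerner and
Merkl 2001 for $d=2$, OpenAI 2026a for $d\ge3$) and, under uniform ellipticity,
the ballisticity conjecture (OpenAI 2026b) are now theorems. For walks without
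a preferred direction, quantitative estimates have required extra structure.
The environment has been taken to be balanced, or of Dirichlet type (Sabot
2011), or a small isotropic perturbation of simple random walk in $d\ge3$
(Bricmont and Kupiainen 1991, Bolthausen and Zeitouni 2007).

We show that the general model is nevertheless monotone, provided that one looks
at a single harmonic function and asks only for its law. In the plane, this
leads to a regularity theory that needs none of the structure just listed.

\medskip
\noindent{\bf Definitions.}
\vspace{-.05in}
\begin{enumerate}
\item Consider a directed graph in which every vertex $x$ has a finite nonempty
set $N(x)$ of out-neighbors. An {\bf environment} $\om$ assigns to each $x$ a
probability vector $\om_x$ on $N(x)$. Throughout the paper these vectors are
{\em independent} and {\bf elliptic}, meaning that $\om_x(y)>0$ a.s.\ for
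$y\in N(x)$. The environment is {\bf uniformly elliptic} if each $\om_x(y)$ is
a.s.\ at least some positive constant. We write $\PP$ and $\EE$ for probability
and expectation over $\om$, and $P^\om_x$ for the law of the chain started at
$x$. The {\bf annealed} law is $\P_x=\EE P_x^\om$.
\item A {\bf domain} is a finite set $D$ that can be left, from each of its
vertices, along a directed path. Its boundary $\partial D$ consists of the
out-neighbors of $D$ that lie outside $D$. Let $\tau_D$ be the exit time from
$D$, and $T_A\ge0$ the hitting time of a set $A$. A function $h$ is
{\bf harmonic} in $D$ if $h(x)=\sum_y\om_x(y)h(y)$ for all $x\in D$. For a
{\em non-random} $f:\partial D\to\R$, let $h_f$ be the harmonic function with
boundary values $f$.
\item A random vector is {\bf positively associated} if any two bounded
continuous increasing functions of it have nonnegative covariance.
\end{enumerate}

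\begin{thm}\label{thm:fkg}
\begin{description}
\item{{\bf (a)}} For every domain $D$ and every $f:\partial D\to\R$, the vector
$\{h_f(x)\}_{x\in D}$ is positively associated.
\item{{\bf (b)}} If the environment is uniformly elliptic, then this vector has
the same law as a coordinatewise nondecreasing function of i.i.d.\ uniform
variables $\{U_x\}_{x\in D}$.
\end{description}
\end{thm}

The function in part (b) is explicit. It solves the nonlinear equation in which
the average $\sum_y\om_x(y)h(y)$ is replaced by its $U_x$-quantile. The same
variables $U_x$ serve for all $D$ and $f$, so different boundary problems can be
glued together. The annealed walk is not Markovian, but a first application of
gluing recovers one half of the strong Markov property.

\begin{cor}\label{cor:markov}
If $A,B$ are nonempty subsets of a domain $D$ and $x\in D$, then
\begin{equation}\label{eq:glue}
\P_x[T_B<\tau_D]\ \ge\ \P_x[T_A<\tau_D]\cdot
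\EE\min_{a\in A}P_a^\om[T_B<\tau_D]\,.
\end{equation}
In particular, $\P_x[T_z<\infty]\ge\P_x[T_y<\infty]\,\P_y[T_z<\infty]$ for all
$x,y,z\in\Z^d$.
\end{cor}

Call a nearest-neighbor environment on $\Z^2$ {\bf rotation invariant} if it is
i.i.d.\ and its law is preserved by the rotation through $\pi/2$. Let
$\La_n=[-n,n]^2\cap\Z^2$. Diameters are measured in the sup norm, and
$A^n=A+\La_n$ is the $n$-neighborhood of $A$. Our main application is the
following Harnack inequality.

\begin{thm}\label{thm:harnack}
For each $L\ge1$ there is a constant $c>0$, depending only on $L$, with the
following property. Consider any rotation invariant environment on $\Z^2$. Let
$n\ge1$, let $A$ be a connected set of diameter at most $Ln$, and let $D$ be a
domain containing $A^n$. Then for all $f\ge0$ and $t>0$,
\begin{equation}\label{eq:harnack}
\PP\Big[\min_A h_f\ge ct\Big]\ \ge\ c\;\PP\Big[\max_A h_f\ge t\Big]\,.
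\end{equation}
Consequently,
\begin{equation}\label{eq:mean}
\EE\max_A h_f\ \le\ c^{-2}\;\EE\min_A h_f\,.
\end{equation}
\end{thm}

No almost sure version is possible. If the local drift is not identically zero,
then with positive probability all the sites in a box have nearly the same
nonzero drift, and the ratio of maximum to minimum can be exponentially large.
Theorem~\ref{thm:harnack} nonetheless controls {\em all} harmonic functions at
once, including those whose boundary values depend on $\om$. Write
$\osc_A h=\max_Ah-\min_Ah$.

\begin{thm}\label{thm:reg}
There are absolute constants $\alpha>0$ and $C<\infty$ such that the following
statements hold for every rotation invariant environment on $\Z^2$ and all
integers $1\le r\le R$.
\begin{description}
\item{{\bf (a)}} There is a random variable $\Theta$ with
$\EE\Theta\le C(r/R)^\alpha$ such that every function $h$ harmonic in
$\La_{R-1}$ satisfies
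$$
\osc_{\La_r}h\ \le\ \Theta\,\osc_{\La_R}h\,.
$$
Hence for each $\alpha'<\alpha$, almost surely all harmonic functions on $\Z^2$
of growth $O(|x|^{\alpha'})$ are constant.
\item{{\bf (b)}} If a non-random connected set $K$ meets both $\La_r$ and the
complement of $\La_R$, then
$$
\EE\max_{x\in\La_r}P_x^\om[\tau_{\La_R}<T_K]\ \le\ C(r/R)^\alpha\,.
$$
\item{{\bf (c)}} For $n\ge2$ and $|k|\le n$,
$$
\frac1{Cn}\ \le\ \P_{(0,n)}\big[\mbox{\rm the first visit to the horizontal
axis is at }(k,0)\big]\ \le\ \frac Cn\,.
$$
\end{description}
\end{thm}

Part (c) says that, up to an absolute constant, the place where the walk first
meets a line is as hard to predict as it is for simple random walk.

Harnack inequalities were known for reversible walks (Delmotte 1999, Barlow
2004) and for balanced walks (Kuo and Trudinger 1990; Berger, Cohen, Deuschel
and Guo 2022). The Liouville theorems of Benjamini, Duminil-Copin, Kozma and
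Yadin (2015) require an environment that is stationary as seen from the walker,
which is not available here. Monotonicity of the velocity was proved by Holmes
and Salisbury (2014) for environments that take two values. We know of no
earlier correlation inequality for general environments, and of no Harnack
inequality that allows arbitrary disorder. Our results stop short of Kalikow's
(1981) problem of deciding recurrence and transience, which remains open; see
Section~6.

The closest antecedents of Theorem~\ref{thm:fkg} concern reachability in random
graphs. They are McDiarmid's (1981) method of replacing the randomness one site
at a time, and the equivalence between threshold models and random edge models
found by Kempe, Kleinberg and Tardos (2003). In the planar arguments, the idea
of forcing two walks to cross comes from Zerner and Merkl (2001), and the
assembly of crossings into circuits comes from Russo (1978) and Seymour and
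Welsh (1978). The use of a path on which a solution is large goes back at least
to Serrin's (1956) proof of the planar Harnack inequality.

Section~2 contains the proofs of Theorem~\ref{thm:fkg} and
Corollary~\ref{cor:markov}. In Section~3 we show that the annealed walk crosses
long rectangles with probability bounded below. These two ingredients are
combined in Section~4 to prove Theorem~\ref{thm:harnack}, and
Theorem~\ref{thm:reg} is deduced in Section~5. Section~6 collects remarks and
open problems.

\section{Replacing averages by quantiles yields monotonicity}
A map $F:\R^{N(x)}\to\R$ will be called an {\bf averaging map} at $x$ if
$$
F(av+b)=aF(v)+b\qquad\mbox{for all }a\ge0\mbox{ and }b\in\R\,,
$$
and for some $\kappa>0$,
\begin{equation}\label{eq:strict}
F(v')-F(v)\ \ge\ \kappa\sum_{y\in N(x)}(v'_y-v_y)\qquad\mbox{whenever }v'\ge v\,.
\end{equation}
Such a map is nondecreasing and $1$-Lipschitz in the sup norm. The linear map
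$v\mapsto\om_x\cdot v$ is an example. For a function $h$ defined on a set
containing $N(x)$, we write $F(h)$ for the value of $F$ on the restriction of $h$.

Given averaging maps $\{F_x\}_{x\in D}$, call $h:D\cup\partial D\to\R$ a
{\em solution} in $D$ if $h(x)=F_x(h)$ for all $x\in D$. It is a
{\em supersolution} if $h(x)\ge F_x(h)$ for all $x\in D$, and a
{\em subsolution} if the reverse inequalities hold. Constants are solutions, as
are nonnegative multiples of solutions. Note also that every subset of a domain
is a domain.

\begin{lem}\label{lem:comp}
Let $D$ be a domain equipped with averaging maps.
\begin{description}
\item{{\bf (i)}} If a subsolution $g$ and a supersolution $h$ satisfy $g\le h$ on
$\partial D$, then $g\le h$ in $D$.
\item{{\bf (ii)}} For each $f:\partial D\to\R$ there is a unique solution with
boundary values $f$. It is nondecreasing in $f$ and in the maps $F_x$.
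\item{{\bf (iii)}} If $h$ is a solution and $x\in D$, then $h\ge h(x)$ along some
directed path from $x$ to $\partial D$.
\end{description}
\end{lem}

\noindent{\sc Proof:}
(i) Suppose that $m=\max(g-h)$ is positive and is attained at $x\in D$. Applying
(\ref{eq:strict}) to $g\le h+m$ gives
$$
g(x)\ \le\ F_x(g)\ \le\ h(x)+m-\kappa\sum_{y\in N(x)}\big(h(y)+m-g(y)\big)\,.
$$
Therefore $g-h=m$ on $N(x)$. Repeating this along a path to $\partial D$ gives a
contradiction.

(ii) Begin with the function that equals $f$ on $\partial D$ and $\min f$ in $D$,
and apply the maps $F_x$ repeatedly. The iterates increase and are bounded by
$\max f$, so they converge to a solution. Uniqueness and monotonicity follow
from (i).

(iii) Let $W$ be the set of vertices that can be reached from $x$ by a path on
which $h\ge h(x)$. If no such path reaches $\partial D$, then $W\subset D$ and
$h<h(x)$ on $\partial W$. This contradicts (i), applied in $W$ to $h$ and a
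constant. \hfill$\Box$

\medskip
The iteration in (ii) also shows that the solution is measurable when the maps
are random. The next lemma is the key observation. A solution evaluates $F_x$ at
a random vector that depends on $F_x$ itself. Even so, the law of the solution
does not depend on how the values of $F_x$ at different vectors are coupled.

\begin{lem}\label{lem:replace}
Let each of $\{F_x\}_{x\in D}$ and $\{F'_x\}_{x\in D}$ be a family of independent
random averaging maps. Suppose that $F_x(v)$ and $F'_x(v)$ have the same law for
every $x$ and every fixed $v$. Then, for any $f:\partial D\to\R$, the two
solutions with boundary values $f$ have the same law.
\end{lem}

\noindent{\sc Proof:}
Take the two families to be independent, and exchange the maps one at a time. It
suffices to treat the exchange at a single vertex $x$, with the maps at all other
vertices held fixed. For $t\in\R$, let $H_t$ be the function that equals $f$ on
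$\partial D$, equals $t$ at $x$, and is a solution in $D\setminus\{x\}$. It does
not involve $F_x$. By uniqueness, the solution $h$ in $D$ satisfies $h=H_{h(x)}$.
We claim that
\begin{equation}\label{eq:key}
h(x)\le t\quad\mbox{if and only if}\quad F_x(H_t)\le t\,.
\end{equation}
If $F_x(H_t)\le t$, then $H_t$ is a supersolution in $D$, so $h(x)\le H_t(x)=t$.
If $F_x(H_t)>t$, then $H_t$ is a subsolution, so $h(x)\ge t$. In this case
equality is impossible, since it would give $h=H_t$ and hence $F_x(H_t)=t$. This
proves (\ref{eq:key}).

For each $t$ the vector $H_t$ is fixed, so the probability of the event on the
right of (\ref{eq:key}) is the same for $F_x$ and $F'_x$. Thus the exchange
preserves the law of $h(x)$, and with it the law of $h=H_{h(x)}$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{thm:fkg}:}
Assume first that the environment is uniformly elliptic. For $0<u<1$, define
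$$
Q_x(u,v)=\inf\big\{t:\ \PP[\om_x\cdot v\le t]\ge u\big\}\,.
$$
Quantiles commute with the maps $s\mapsto as+b$ for $a\ge0$, and they respect
almost sure inequalities. If $v'\ge v$, then
$\om_x\cdot v'\ge\om_x\cdot v+\kappa\sum_y(v'_y-v_y)$ a.s., for a non-random
$\kappa>0$. Hence $Q_x(u,\cdot)$ is an averaging map for every $u$. It is
nondecreasing in $u$.

Let $\{U_x\}$ be i.i.d.\ uniform on $(0,1)$, and let $\hat h_f$ be the solution
with boundary values $f$ of the {\bf quantile equations}
\begin{equation}\label{eq:quant}
h(x)=Q_x(U_x,h)\,,\qquad x\in D\,.
\end{equation}
For fixed $v$, the variable $Q_x(U_x,v)$ is distributed as $\om_x\cdot v$. By
Lemma~\ref{lem:replace}, $\hat h_f$ has the law of $h_f$. By
Lemma~\ref{lem:comp}(ii), it is nondecreasing in every $U_x$. This proves (b).
The inequality of Harris (1960) states that increasing functions of independent
real variables are nonnegatively correlated, so (a) follows in this case.

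For a general elliptic environment, set
\begin{equation}\label{eq:eps}
\om^\varepsilon_x(y)=(1-\varepsilon)\,\om_x(y)+\frac{\varepsilon}{|N(x)|}\,.
\end{equation}
This environment is uniformly elliptic. The linear system that defines $h_f$ is
a.s.\ invertible, so the corresponding harmonic functions converge a.s.\ to $h_f$
as $\varepsilon\to0$. Positive association passes to the limit. \hfill$\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{cor:markov}:}
By (\ref{eq:eps}) and bounded convergence, we may assume uniform ellipticity. For
$S\subset D$, let $g_S$ equal $1$ on $S$ and $0$ on $\partial D$, and solve the
quantile equations in $D\setminus S$. Then $g_S$ is increasing in $U$, and it has
the law of the function $x\mapsto P^\om_x[T_S<\tau_D]$. Since $0\le g_B\le1$, the
function $g_B$ is a supersolution in all of $D$. Comparison in $D\setminus A$
gives
$$
g_B\ \ge\ \big(\min_A g_B\big)\,g_A\,.
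$$
Taking expectations and applying Harris' inequality yields (\ref{eq:glue}). For
the last assertion, take $A=\{y\}$ and $B=\{z\}$, and let $D$ increase to $\Z^d$.
\hfill$\Box$

\section{Intersecting walks cross long rectangles}
From now on the environment is a rotation invariant one on $\Z^2$, and no
constant depends on its law. We shall often use the following consequence of
symmetry: an annealed walk started at the center of a square $(-k,k)^2$ leaves
through each side with probability $1/4$. The aim of this section is to pass from
squares to rectangles.

\begin{prop}\label{prop:cross}
For every integer $L\ge2$ there is $c_L>0$ such that for all integers $m\ge1$,
the annealed walk started at $(m,0)$ leaves $(0,Lm)\times(-m,m)$ through its
right side with probability at least $c_L$.
\end{prop}

The difficulty is that a walk cannot be restarted, since it remembers the
environment it has seen. We therefore work backwards from the target. Given a
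starting point from which the target is often reached, we find a more distant one
whose walk often runs into the first walk.

In this section $|\cdot|$ is the Euclidean norm and $B(y,R)$ is a Euclidean ball.
Given a domain $D$ and a set $T\subset\partial D$, write
$$
u(x)=\P_x[\mbox{the walk exits $D$ at a point of $T$}]\,.
$$

\begin{lem}\label{lem:attach}
Let $x,y\in D$, and let $X$ and $Y$ be independent walks with laws $\P_x$ and
$\P_y$, each stopped on exiting $D$. Let $\pi$ be the probability that $Y$ ends in
$T$ and $X$ meets the trace of $Y$. Then $u(x)\ge\pi^2/4$.
\end{lem}

\noindent{\sc Proof:}
Let $\rho$ be the first time at which $X$ lies in the trace of $Y$. For any given
values of $Y$ and of $X[0,\rho]$, the two paths use the transition vectors at
disjoint sets of sites. The event in question therefore has the same probability
$\pi$ if the two walks are run, conditionally independently, in a single
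environment $\om$. Do so, and let $h(z)$ be the $P^\om_z$-probability of exiting at
$T$.

By the strong Markov property given $\om$, the probability that $Y$ visits the set
$\{h<\pi/2\}$ and ends in $T$ is at most $\pi/2$. Hence with probability at least
$\pi/2$, the time $\rho$ is finite and $h(X_\rho)\ge\pi/2$. Given $\om$ and $Y$, the
time $\rho$ is a stopping time for $X$. Thus
$u(x)\ge\EE[h(X_\rho);\,\rho<\infty]\ge\pi^2/4$. \hfill$\Box$

\medskip
The next lemma shows that the walk cannot keep to a thin cross.

\begin{lem}\label{lem:quad}
Let $e,e'$ be orthonormal vectors and let $R\ge10$. With $\P_0$-probability at
least $2^{-14}$, the walk visits the quadrant
$\{z:\ z\cdot e\ge R,\ z\cdot e'\ge R\}$ no later than its exit from $B(0,40R)$.
\end{lem}

\noindent{\sc Proof:}
Use the coordinates $s=z\cdot e$ and $t=z\cdot e'$. Consider the cross
${\cal C}=\{\min(|s|,|t|)<R\}$ and the square ${\cal S}=\{\max(|s|,|t|)<10R\}$.
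Both are invariant under a quarter turn, which permutes cyclically the four
quadrants that form the complement of ${\cal C}$. If the walk has probability at
least $1/2$ of leaving ${\cal C}$ no later than it leaves ${\cal S}$, then the
assertion holds with $1/8$ in place of $2^{-14}$.

Otherwise, for each of the four arms of ${\cal C}$, there is probability at least
$1/8$ that the walk stays in ${\cal C}$ and exits ${\cal S}$ through that arm. Let
$D$ be the set of lattice points of $B(0,40R)$ outside the given quadrant, and let
$T$ be the part of $\partial D$ in the quadrant. Choose a lattice point $y$ within
distance $1$ of $(s,t)=(5R,-5R)$, and apply Lemma~\ref{lem:attach} with $x=0$. With
probability at least $1/64$, both of the following occur:
\begin{itemize}
\item $X$ stays in ${\cal C}$ until it exits ${\cal S}$ in the direction $e$;
\item $Y$, if it were not stopped, would stay in $y+{\cal C}$ until it exits
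$y+{\cal S}$ in the direction $e'$.
\end{itemize}
On this event $X$ goes from $s\le2R$ to $s\ge10R$ inside the strip $|t|<R$, without
leaving $D$. The walk $Y$ ends in $T$, and on the way it goes from $t\le-3R$ to
$t\ge R$ inside the strip $|s-5R|<2R$. The two lattice paths must share a vertex.
Thus $\pi\ge2^{-6}$ and $u(0)\ge2^{-14}$. \hfill$\Box$

\medskip
We also need a standard topological fact. The {\em displacement} of a finite path
is its last vertex minus its first.

\begin{lem}\label{lem:diff}
If the lattice paths $\gamma$ and $\sigma$ have displacements $a$ and $b$, then the
set $\gamma-\sigma=\{z-w:\ z\in\gamma,\ w\in\sigma\}$ has at least $|\det(a,b)|$
elements.
\end{lem}

\noindent{\sc Proof:}
We may assume that $\det(a,b)\ne0$. For any $x\in\Z^2$, the sets $\gamma+\Z a$ and
$x+\sigma+\Z b$ are traces of doubly infinite periodic paths that follow two
non-parallel lines. They therefore intersect. This means that $\gamma-\sigma$ meets
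every coset of $\Z a+\Z b$ in $\Z^2$, and there are $|\det(a,b)|$ cosets.
\hfill$\Box$

\begin{lem}\label{lem:step}
Suppose that $R\ge10$ and that $D$ contains all the lattice points of $B(y,100R)$.
Then for every unit vector $e$ there is a lattice point $x$ with
\begin{equation}\label{eq:where}
|x-y|\le50R\quad\mbox{and}\quad(x-y)\cdot e\ge R/2
\end{equation}
such that $u(x)\ge c\,u(y)^2$, where $c>0$ is an absolute constant.
\end{lem}

\noindent{\sc Proof:}
Put $r=R/10$. Let $Y$ have law $\P_y$, and let ${\cal A}$ be the event that it exits
$D$ at $T$. Let $\gamma$ be its initial segment, up to the first time it is at
distance at least $r$ from $y$. The displacement $a$ of $\gamma$ has $|a|\ge r$.

Choose a unit vector $e'\perp e$ and consider the quadrants
$$
{\cal Q}_1=\{z\cdot e\le-R,\ z\cdot e'\le-R\}\,,\qquad
{\cal Q}_2=\{z\cdot e\le-R,\ z\cdot e'\ge R\}\,.
$$
A quarter turn $\theta$ carries ${\cal Q}_1$ to ${\cal Q}_2$. Let $W$ have law $\P_0$
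and be independent of $Y$. Let ${\cal E}_i$ be the event that $W$ visits
${\cal Q}_i$ no later than its exit from $B(0,40R)$. On ${\cal E}_i$, stop $W$ when
it first visits ${\cal Q}_i$. Let $\sigma_i$ be the final segment of the stopped
path, starting from the last time it is at distance at least $r$ from its endpoint.
The displacement $b_i$ of $\sigma_i$ has $|b_i|\ge r$.

By rotation invariance, $b_2$ on ${\cal E}_2$ is distributed as $\theta b_1$ on
${\cal E}_1$. Moreover $|\det(a,b)|+|\det(a,\theta b)|\ge|a||b|$ for all vectors $a$
and $b$. Lemma~\ref{lem:quad} therefore shows that for one of $i=1,2$,
\begin{equation}\label{eq:det}
\EE\big[\,|\det(a,b_i)|\,;\ {\cal A}\cap{\cal E}_i\big]\ \ge\ 2^{-15}r^2\,u(y)\,.
\end{equation}

The path $\gamma$ lies within distance $r+1$ of $y$, and $\sigma_i$ lies within
distance $r+1$ of a point of ${\cal Q}_i\cap B(0,40R+1)$. Hence every
$x\in\gamma-\sigma_i$ satisfies (\ref{eq:where}). For such an $x$, the translated
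path $x+W$ meets $\gamma$ before leaving $B(y,100R)$.

For each fixed $x$, the walk $x+W$ has law $\P_x$. Denote by $\pi(x)$ the
probability in Lemma~\ref{lem:attach}. Combining Lemma~\ref{lem:diff} with
(\ref{eq:det}) gives
$$
\sum_x\pi(x)\ \ge\ 2^{-15}r^2\,u(y)\,,
$$
where the sum is over the lattice points that satisfy (\ref{eq:where}). There are at
most $(101R)^2$ of these, so one of them has $\pi(x)\ge2^{-35}u(y)$. Now apply
Lemma~\ref{lem:attach}. \hfill$\Box$

\medskip
\noindent{\bf Proof of Proposition \ref{prop:cross}:}
By symmetry $\EE\,\om_x(y)=1/4$, so the straight path to the right side has annealed
probability at least $4^{-Lm}$. This settles the case $m<10^7$.

For larger $m$, let $D$ consist of the lattice points in
$(m/2,(L+1)m)\times(-m/2,m/2)$, and let $T$ be its right side. The point
$z_0=((L+1)m-\lfloor m/4\rfloor,\,0)$ is the center of a square in $D$ whose right
side lies in $T$. Thus $u(z_0)\ge1/4$. Choose points $z_1,\ldots,z_J=(m,0)$ in order
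along the segment from $z_0$ to $(m,0)$, with consecutive distances at most $m/20$
and with $J\le20(L+1)$. Put $R=10^{-6}m$.

Suppose that $y$ is a lattice point with $m/20<|y-z_j|\le m/10$. Then
Lemma~\ref{lem:step} applies. Taking $e$ to point from $y$ to $z_j$, we obtain $x$
with $u(x)\ge c\,u(y)^2$ and
$$
|x-z_j|^2\ \le\ |y-z_j|^2-R\,|y-z_j|+2500R^2\ \le\ |y-z_j|^2-Rm/40\,.
$$
At most $10^6$ such steps bring us within distance $m/20$ of $z_j$, and hence within
distance $m/10$ of $z_{j+1}$. Starting from $z_0$, after at most $10^6J$ steps in all
we find a lattice point $x$ with $|x-(m,0)|\le m/20$ and $u(x)\ge c_L$. If a path from
$x$ that exits $D$ at $T$ is translated so as to start at $(m,0)$, then it leaves
$(0,Lm)\times(-m,m)$ through the right side. The proposition follows from translation
invariance. \hfill$\Box$

\section{Gluing crossings yields the Harnack inequality}
Until the end of the proof of Proposition~\ref{prop:spread}, we assume uniform
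ellipticity. Solutions and supersolutions refer to the quantile equations
(\ref{eq:quant}), and an {\em increasing event} is one that is increasing in the
variables $U_x$.

Fix an integer $m\ge1$. The standard {\bf corridor} is the set of lattice points in
$(0,29m)\times(-m,m)$. Its {\em head} is $[22m,28m]\times[-m,m]$ and its {\em tail} is
$[2m,22m]\times[-m,m]$. Let $g$ be the solution in the corridor with boundary values
$1$ on the right side and $0$ elsewhere. Put $p=c_{29}/2$, and call the corridor
{\bf open} if $g(m,0)\ge p$. This event is increasing. By Theorem~\ref{thm:fkg} and
Proposition~\ref{prop:cross}, we have $\EE g(m,0)\ge2p$. Since $g\le1$, the corridor is
open with probability at least $p$. The same definitions and the same bound apply to
all translates and quarter turns of the standard corridor.

\begin{lem}\label{lem:corridor}
Let $h$ be a nonnegative supersolution in an open corridor. If $h\ge t$ on a path that
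crosses the head the short way, then $h\ge pt$ on a path that crosses the tail the long
way.
\end{lem}

\noindent{\sc Proof:}
Consider the standard corridor, and let $\beta$ be the given path. Let $W$ be the set
of vertices that can be reached from $(m,0)$ within the corridor without touching
$\beta$. The path $\beta$ separates $W$ from the right side. So at each vertex of
$\partial W$, either $h\ge t\ge tg$ or $g=0$. Lemma~\ref{lem:comp}(i) gives $h\ge tg$ on
$W\cup\partial W$.

By Lemma~\ref{lem:comp}(iii), there is a path from $(m,0)$ to the boundary of the
corridor on which $g\ge p$. It must end on the right side, so it meets $\beta$. Its
initial part, up to its first vertex on $\beta$, lies in $W\cup\partial W$ and contains
a long crossing of the tail. \hfill$\Box$

\medskip
For $z\in m\Z^2$, let $\G_z$ be the event that all the corridors whose closed
rectangles lie in $z+[-30m,30m]^2$ and have corners in $m\Z^2$ are open. The number of
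these corridors does not depend on $m$. By Harris' inequality, $\PP[\G_z]$ is bounded
below by an absolute constant.

\begin{lem}\label{lem:circuit}
Suppose that $\G_z$ occurs, and let $h$ be a nonnegative supersolution in
$z+\La_{30m}$. If $h\ge t$ on a path from $z+\La_m$ to a point at sup-distance $3m$ from
$z$, then $h\ge p^4t$ throughout $z+\La_{3m}$.
\end{lem}

\noindent{\sc Proof:}
Take $z=0$ and measure lengths in units of $m$. Lemma~\ref{lem:corridor} gives the
following rule. A short crossing of a $6\times2$ rectangle on which $h\ge s$ produces
long crossings on which $h\ge ps$, in each of the two $20\times2$ rectangles that
prolong it at its ends. We apply this rule four times; all the corridors involved lie
in $[-30,30]^2$.

After a rotation, the given path contains a vertical crossing of $[-3,3]\times[1,3]$.
\begin{enumerate}
\item We obtain a horizontal crossing of $[-23,-3]\times[1,3]$ with $h\ge pt$. It
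contains a short crossing of $[-9,-7]\times[-1,5]$.
\item We obtain vertical crossings of $[-9,-7]\times[5,25]$ and of
$[-9,-7]\times[-21,-1]$ with $h\ge p^2t$. They contain short crossings of
$[-11,-5]\times I$, for $I=[-7,-5]$, $I=[5,7]$ and $I=[9,11]$.
\item For these three intervals $I$, we obtain horizontal crossings of
$[-5,15]\times I$ with $h\ge p^3t$. The last one contains short crossings of
$J\times[7,13]$, for $J=[-5,-3]$ and $J=[3,5]$.
\item For these two intervals $J$, we obtain vertical crossings of $J\times[-13,7]$
with $h\ge p^4t$.
\end{enumerate}
Thus $h\ge p^4t$ on long crossings of the four rectangles
$$
[-5,5]\times[-7,-5]\,,\quad[-5,5]\times[5,7]\,,\quad
[-5,-3]\times[-7,7]\,,\quad[3,5]\times[-7,7]\,.
$$
Their union contains a circuit, and every point of $[-3,3]^2$ lies on it or inside it.
Comparing $h$ with a constant inside the circuit completes the proof. \hfill$\Box$

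\begin{prop}\label{prop:spread}
For each $L\ge1$ there is $c=c(L)>0$ with the following property. For every connected
set $A$ of diameter at most $Ln$, there is an increasing event $\G$ with
$\PP[\G]\ge c$ on which the following holds. If $h$ is a nonnegative supersolution in
$A^n$, and $h\ge t$ on a path from $A$ to $\partial A^n$, then $h\ge ct$ on $A$.
\end{prop}

\noindent{\sc Proof:}
Suppose first that $n\ge100$, and take $m=\lfloor n/40\rfloor$. Assign to each point of
$A$ a nearest point of $m\Z^2$, and let $Z$ be the set of points so obtained. The size
of $Z$ is bounded in terms of $L$, and $z+\La_{30m}\subset A^n$ for all $z\in Z$. Since
$A$ is connected, any two points of $Z$ are joined by a chain in $Z$ with steps of sup
norm at most $2m$. Let $\G=\bigcap_{z\in Z}\G_z$. Harris' inequality bounds $\PP[\G]$
below in terms of $L$.

On $\G$, Lemma~\ref{lem:circuit} applies at the point $z\in Z$ assigned to the start of
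the given path. It yields $h\ge p^4t$ on $z+\La_{3m}$. If $z'\in Z$ is within
sup-distance $2m$ of $z$, then $z+\La_{3m}$ contains a horizontal path of length $3m$
starting at $z'$. The lemma then applies at $z'$, with $p^4t$ in place of $t$.
Continuing along chains, we get $h\ge p^{4|Z|}t$ on $A$.

If $n<100$, then $|A|$ is bounded in terms of $L$, and we let $\G$ be the event that
$U_x>3/4$ for all $x\in A$. By symmetry $\PP[\om_x(y)\ge1/4]\ge1/4$ for each neighbor
$y$ of $x$. So for $u>3/4$, the $u$-quantile of $\om_x(y)$ is at least $1/4$. On $\G$ it
follows that $h(x)\ge Q_x(U_x,h)\ge h(y)/4$ for all $x\in A$ and all neighbors $y$ of
$x$. Hence $h\ge4^{-|A|}t$ on $A$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{thm:harnack}:}
Assume first that the environment is uniformly elliptic. If $\max_A\hat h_f\ge t$, then
by Lemma~\ref{lem:comp}(iii) we have $\hat h_f\ge t$ along a path from $A$ to
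$\partial D$. This path passes through $\partial A^n$. Proposition~\ref{prop:spread}
therefore gives
$$
\G\cap\Big\{\max_A\hat h_f\ge t\Big\}\ \subset\ \Big\{\min_A\hat h_f\ge ct\Big\}\,.
$$
Both events on the left are increasing. Since $\hat h_f$ has the law of $h_f$, Harris'
inequality yields (\ref{eq:harnack}).

In general, the environments $\om^\varepsilon$ in (\ref{eq:eps}) are rotation invariant,
so they satisfy (\ref{eq:harnack}) with a constant that does not depend on
$\varepsilon$. Apply that inequality at a level $s<t$ and let $\varepsilon\to0$, to get
$\PP[\min_Ah_f\ge cs]\ge c\,\PP[\max_Ah_f\ge t]$. Then let $s\uparrow t$. Integrating
(\ref{eq:harnack}) over $t$ gives (\ref{eq:mean}). \hfill$\Box$

\section{Independent annuli give H\"older regularity}
\noindent{\bf Proof of Theorem \ref{thm:reg}:}
For $n\ge1$, consider the annulus and the loop
$$
D_n=\{z:\ n<\|z\|_\infty<5n\}\,,\qquad A_n=\{z:\ \|z\|_\infty=3n\}\,.
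$$
The set $A_n$ is connected, its diameter is $6n$, and its $n$-neighborhood lies in $D_n$.
Thus the results of Section~4 apply with $L=6$; let $c$ be the resulting constant. Let
$k$ be the largest integer with $5^kr\le R$. We shall use the scales $n=5^jr$ for
$0\le j<k$. The corresponding annuli are disjoint.

\smallskip\noindent{\bf (a)}
Let $H(x,y)$ be the $P^\om_x$-probability of exiting $D_n$ at $y$. Define
$$
\beta_n=\sum_{\|y\|_\infty=5n}\ \min_{x\in A_n}H(x,y)\,.
$$
This variable depends only on the environment in $D_n$. The annealed walk from $(3n,0)$
leaves the square of radius $2n$ around its starting point through the right side with
probability $1/4$, and in that case it exits $D_n$ on the outer boundary. Applying
(\ref{eq:mean}) to each of the functions $H(\cdot,y)$ and summing, we get
$\EE\beta_n\ge c^2/4$.

For $x\in A_n$, the exit distribution from $\La_{5n-1}$ under $P_x^\om$ dominates the
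restriction of $H(x,\cdot)$ to the outer boundary. All these exit distributions therefore
share a common part of mass $\beta_n$. Using also the maximum principle, we find that
every $h$ harmonic in $\La_{5n-1}$ satisfies
$$
\osc_{\La_n}h\ \le\ \osc_{A_n}h\ \le\ (1-\beta_n)\,\osc_{\La_{5n}}h\,.
$$
Take $\Theta=\prod_{j<k}(1-\beta_{5^jr})$. The factors are independent, so
$\EE\Theta\le(1-c^2/4)^k$. This is the required bound, with $5^{-\alpha}=1-c^2/4$.

For fixed $r$ and $R=5^kr$, Markov's inequality and the Borel--Cantelli lemma give
$\Theta=o(R^{-\alpha'})$ a.s.\ as $k\to\infty$. Hence a.s.\ every harmonic function of
growth $O(|x|^{\alpha'})$ is constant on every $\La_r$.

\smallskip\noindent{\bf (b)}
Let $g(x)=P^\om_x[T_K\le\tau_{D_n}]$ and $\gamma_n=\min_{A_n}g$. We claim that
$\EE\gamma_n\ge c^2$. By (\ref{eq:eps}) we may assume uniform ellipticity. Then $g$ has
the law of the function $\hat g$ that equals $1$ on $K$, vanishes on
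$\partial D_n\setminus K$, and solves the quantile equations in $D_n\setminus K$. This
function is a supersolution in all of $D_n$. The set $K$ contains a path from $A_n$ to
the boundary of its $n$-neighborhood, so the claim follows from
Proposition~\ref{prop:spread}.

A walk from $\La_r$ that leaves $\La_R$ visits each loop $A_n$ in turn, and it exits $D_n$
before reaching the next loop. By the strong Markov property given $\om$,
$$
\max_{x\in\La_r}P_x^\om[\tau_{\La_R}<T_K]\ \le\ \prod_{j<k}(1-\gamma_{5^jr})\,.
$$
The factors are again independent, so the expectation is at most $(1-c^2)^k$.

\smallskip\noindent{\bf (c)}
Denote the probability in question by $a(k)$, where now $|k|\le n$. By translation
invariance, $a(k)$ is the annealed probability that the walk from $(-k,n)$ first meets
the axis at the origin. The segment $A=\{(j,n):\ |j|\le n\}$ has diameter at most
$6\lfloor n/2\rfloor$, and its $\lfloor n/2\rfloor$-neighborhood lies in the open upper
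half-plane. Apply (\ref{eq:mean}) in rectangles that increase to this half-plane, with $f$
the indicator of the origin. It shows that any two of the numbers $a(k)$ are within a
factor $c^{-2}$ of each other. Their sum is at most $1$. It is at least $1/4$, because the
bottom side of the square of radius $n$ around $(0,n)$ lies on the axis. \hfill$\Box$

\section{Concluding remarks and questions}
\begin{enumerate}
\item Is the walk recurrent in every rotation invariant environment on $\Z^2$, and
transient in every elliptic i.i.d.\ environment on $\Z^d$ for $d\ge3$? We have not been
able to settle either question. Theorem~\ref{thm:reg}(b) implies that the planar walk
a.s.\ hits any given infinite connected set, but it says nothing about single points.

\item Theorem~\ref{thm:fkg} concerns one harmonic function at a time. The joint law of
$h_f$ and $h_{f'}$ is in general different from that of $\hat h_f$ and $\hat h_{f'}$, since
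$f\mapsto\hat h_f$ need not be linear. The proof of Theorem~\ref{thm:reg}(a) uses both
descriptions: monotonicity for each exit point separately, and linearity to sum over the
exit points.

\item Lemma~\ref{lem:replace} does not require the original maps to be linear. For
example, let each site carry an independent random finite array of uniformly elliptic
transition vectors, from which two players choose a row and then a column. The resulting
max-min maps are averaging maps, and the proof of Theorem~\ref{thm:fkg} shows that the
value of the game is positively associated.

\item Does Theorem~\ref{thm:harnack} hold for symmetric environments on $\Z^d$ with
$d\ge3$? Theorem~\ref{thm:fkg} is available in every dimension, but Sections~3 and~4 force
paths to meet. The construction of Benjamini, Pemantle and Peres (1998) shows that already
in $\Z^3$, two independent random paths can have very few intersections.

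\item Fix a rotation invariant law, and let $h_f$ be a nonnegative harmonic function in
$\La_{2n}$ that is not identically zero. Is the ratio
$\max_{\La_n}h_f/\min_{\La_n}h_f$ tight as $n\to\infty$, uniformly in $f$? A positive answer
would be strong evidence against trapping on all scales in the plane.

\item Without rotation invariance, is the planar walk always either directionally transient,
or subject to a Harnack inequality in suitable parallelograms whose shape may depend on the
scale?
\end{enumerate}

\renewcommand{\baselinestretch}{1.0}\normalsize
\end{document}
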